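\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Z}{\mathbb{Z}}

\title{Morse elements, contracting elements, and acylindrical hyperbolicity in finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We construct a finitely presented group that contains a Morse element but is neither virtually cyclic nor acylindrically hyperbolic. It has a finite two-dimensional classifying space, and no action of general type on a hyperbolic space. In the other direction, we construct finitely presented acylindrically hyperbolic groups that have no contracting element in any Cayley graph. They provide finitely presented groups whose divergence is strictly between linear and quadratic, down to $n \log\log n$, a bound we show to be optimal among acylindrically hyperbolic groups.
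\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to show that three standard ways of detecting negative curvature in a group are different from one another, even for finitely presented groups. Let $g$ be an element of a finitely generated group $G$ such that $n \mapsto g^n$ is a quasi-isometric embedding. Recall that $g$ is \emph{contracting} in a Cayley graph of $G$ if the balls disjoint from $\langle g \rangle$ have uniformly bounded nearest-point projections on $\langle g \rangle$. It is \emph{Morse} if every quasi-geodesic with endpoints in $\langle g \rangle$ stays in a neighbourhood of $\langle g \rangle$ whose size depends only on the quasi-geodesic constants. All our Cayley graphs are taken with respect to finite generating sets. For groups that are not virtually cyclic, theorems of Bestvina--Bromberg--Fujiwara \cite{BBF15} and Sisto \cite{Sis16} give
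\begin{equation}\label{eq:chain}
\begin{array}{c} \text{contracting element} \\ \text{in some Cayley graph} \end{array}
\ \Rightarrow \
\begin{array}{c} \text{acylindrically} \\ \text{hyperbolic} \end{array}
\ \Rightarrow \
\begin{array}{c} \text{Morse} \\ \text{element.} \end{array}
\end{equation}

\medskip \noindent
In many familiar classes these implications can be reversed. Ciobanu and Genevois \cite{CG25} show that the three conditions agree for periagroups, a family containing Coxeter groups and graph products, and they combine this with \cite{GY22} to study conjugacy growth. The last two conditions agree for CAT(0) groups \cite{CS15, BBF15} and for hierarchically hyperbolic groups \cite{ABD21}. On the other hand, Olshanskii, Osin and Sapir \cite{OOS09} built Tarski monsters with Morse elements. These are infinitely presented limits of hyperbolic groups. Recently, Abbott and Zbinden \cite{AZ26} gave a finitely generated Morse local-to-global group for which the second implication cannot be reversed. Whether it can be reversed for finitely presented groups is a well-known question, usually attributed to Osin \cite{Osi16}.

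\medskip \noindent
Our main result is that it cannot. The Morse element we find is even \emph{weakly contracting} (Definition~\ref{def:weak}), which is the version of contraction that does not depend on the generating set. An action on a hyperbolic space is \emph{of general type} if there are two loxodromic elements with no common fixed point at infinity.

\begin{thm}\label{thm:main}
There is a group $G$, given by an explicit aspherical presentation with $8$ generators and $26$ relations, that contains $\mathbb{F}_2 \times \mathbb{F}_2$ and satisfies the following.
\begin{itemize}
	\item[(i)] $G$ has a weakly contracting element, and hence a Morse element.
	\item[(ii)] No finite-index subgroup of $G$ has an action of general type on a hyperbolic space. In particular, $G$ is not acylindrically hyperbolic.
	\item[(iii)] Every element of $[G,G]$ is a commutator.
\end{itemize}
\end{thm}

\noindent
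The presentation is written down at the beginning of Section~\ref{section:Group}. A Morse element produces cut points in all asymptotic cones \cite[Proposition~3.24]{DMS10}, and (iii) forces every homogeneous quasimorphism to vanish on $[G,G]$. Therefore:

\begin{cor}
There is a group with a finite classifying space, not virtually cyclic, all of whose asymptotic cones have cut points and all of whose homogeneous quasimorphisms are homomorphisms.
\end{cor}

\paragraph{Contracting elements in Cayley graphs.} We next consider the first implication in (\ref{eq:chain}). A pseudo-Anosov element may fail to be contracting in a particular Cayley graph of a mapping class group \cite{RV21}. For general acylindrically hyperbolic groups, the counting results of Ding and Yang \cite{DY26a, DY26b} are obtained without a contracting element in the Cayley graph. We show that there may indeed be none, whichever element and generating set one tries.

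\begin{thm}\label{thm:NoContracting}
The group
$$\langle s,z,e,t \mid szs^{-1}=z^2, \ [e,s]=[e,z]=1, \ tet^{-1}=ez \rangle$$
is acylindrically hyperbolic and has no weakly contracting element. Consequently, it has no contracting element in any Cayley graph, nor for any proper cobounded action on a geodesic space.
\end{thm}

\begin{cor}
Among finitely presented groups that are not virtually cyclic, neither implication in (\ref{eq:chain}) can be reversed. Moreover, acylindrical hyperbolicity neither implies nor follows from the existence of a weakly contracting element.
\end{cor}

\paragraph{Divergence.} Fix $0<\delta \leq 1/2$ once and for all. Following Gersten \cite{Ger94}, the \emph{divergence} $\Div(n)$ of a Cayley graph is the least $\ell \leq \infty$ such that any two elements of length $n$ are joined by a path of length $\leq \ell$ whose vertices all have length $\geq \delta n$. We write $f \asymp g$ if $f/g$ is bounded above and below by positive constants for large $n$.

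\medskip \noindent
Which functions occur for finitely presented groups is a question studied in \cite{Ger94, Mac02, BD14, BT21}. Brady and Tran \cite{BT21} realise $n^\alpha$ for a dense set of $\alpha \geq 2$. As far as we know, all previous examples strictly between linear and quadratic, such as those of \cite{OOS09}, are infinitely presented. Theorem~\ref{thm:NoContracting} comes from examples in this range.

\begin{thm}\label{thm:Divergence}
Let $f(n)$ be $n\log\log n$, or $n \log n$, or $n^\alpha$ with $\alpha \in (1,2]$ rational. There is a finitely presented acylindrically hyperbolic group with $\Div \asymp f$. On the other hand, every finitely generated acylindrically hyperbolic group satisfies
$$\limsup_{n \to \infty} \frac{\Div(n)}{n \log\log n}>0.$$
\end{thm}

\paragraph{On the proof of Theorem~\ref{thm:main}.} Our group is an ascending HNN extension of a finitely generated group $U$ along an endomorphism $\varphi$. The stable letter allows us to deduce infinitely many relations of $U$ from finitely many, as in the work of Olshanskii and Sapir \cite{OS02}. We need $\varphi(U)$ to have two properties that pull in opposite directions.

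\medskip \noindent
First, it must be expensive to travel between two points of $\varphi(U)$, even if all the other cosets of $\varphi(U)$ can be crossed in one step. This is a quantitative form of the properness condition in the definition of a hyperbolically embedded subgroup \cite{DGO17}, but with no hyperbolicity assumption. In Section~\ref{section:Contracting}, we prove that it makes the stable letter weakly contracting. Second, a whole coset $q\varphi(U)$ must lie in a single conjugacy class. This is what rules out actions of general type.

\medskip \noindent
In Section~\ref{section:Isolated}, we obtain both properties at once. Conjugation erases a word letter by letter, while inserting junk further along the word. The process terminates for the same reason as in the hydra game of Dison and Riley \cite{DR13}, and the junk keeps distinct cosets of $\varphi(U)$ from running parallel. The idea of inserting junk to gain malnormality is taken from Wagner's noisy $S$-machines \cite{Wag24}. Theorem~\ref{thm:main} is proved in Section~\ref{section:Group}. Theorems~\ref{thm:NoContracting} and~\ref{thm:Divergence} are proved in Section~\ref{section:Divergence}, which depends only on Section~\ref{section:Weak}.

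\section{A criterion for weak contraction}\label{section:Contracting}

\noindent
We first recall the notion of weak contraction, and then give a condition under which the stable letter of an ascending HNN extension satisfies it. Paths in Cayley graphs are edge paths, $d$ is the word metric, and $|g|=d(1,g)$.

\subsection{Weakly contracting elements}\label{section:Weak}

\begin{definition}[cf.\ \cite{MM99}]\label{def:weak}
An element $g$ of a finitely generated group $G$ is \emph{weakly contracting} if $n \mapsto g^n$ is a quasi-isometric embedding and there are constants $K,\epsilon>0$ and a map $\pi : G \to \langle g \rangle$, equal to the identity on $\langle g \rangle$, such that
$$d(x,y) \leq \max \big( 1, \ \epsilon \, d(x, \langle g \rangle) \big) \ \Rightarrow \ d(\pi(x),\pi(y)) \leq K.$$
\end{definition}

\noindent
This does not depend on the finite generating set. An element that is contracting for a proper cobounded action on a geodesic space is weakly contracting: pull back the nearest-point projection to its orbit. The next lemma is standard \cite{MM99, Beh06}, and we include the short argument.

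\begin{lemma}\label{lem:Weak}
Let $g \in G$ be weakly contracting. Then $g$ is Morse, and there is $c>0$ such that $\Div(|g^n|) \geq cn^2$ for all large $n$.
\end{lemma}

\begin{proof}
The definition gives $d(x,\pi(x)) \leq (K+1)d(x,\langle g \rangle)$. It also shows that, for $R \geq 1/\epsilon$, a path of length $\ell$ staying at distance $\geq R$ from $\langle g \rangle$ has an image under $\pi$ of diameter at most $K(\ell/\lfloor \epsilon R \rfloor +1)$.

\medskip \noindent
Consider a path with endpoints in $\langle g \rangle$ whose subpaths, from $x$ to $y$ say, have length at most $\kappa d(x,y)+\kappa$. Choose an integer $R$ with $\lfloor \epsilon R \rfloor \geq 2\kappa K$. A maximal subpath at distance $\geq R$ from $\langle g \rangle$ has its endpoints at distance exactly $R$, so its length $\ell$ satisfies
$$\ell \leq \kappa \big( 2(K+1)R+K+1 \big) + \ell/2.$$
Hence $\ell$ is bounded in terms of $\kappa$, and $g$ is Morse.

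\medskip \noindent
Next, consider a path from $g^{-n}$ to $g^n$ whose vertices have length $\geq \delta |g^n|$. If $c_1>0$ is small enough, each of its vertices $x$ with $\pi(x) \in \{g^i : |i| \leq c_1n\}$ satisfies $d(x,\langle g \rangle) \geq c_1n$. As $\pi$ is Lipschitz, there is a subpath made of such vertices whose image has diameter at least a constant times $n$. By the first paragraph, its length is at least a constant times $n^2$.
\end{proof}

\subsection{Ascending HNN extensions}

\begin{definition}\label{def:Isolated}
Let $U,V$ be groups with fixed finite generating sets, $\varphi : V \to U$ an injective homomorphism, and $H:=\varphi(V)$. A \emph{detour of length $n$} is a sequence $u_0, \ldots, u_n \in U$ with $u_0,u_n \in H$ such that, for every $1 \leq i \leq n$,
\begin{itemize}
	\item either $u_{i-1}^{-1}u_i$ is a generator of $U$ or the inverse of one,
	\item or $u_{i-1}H=u_iH \neq H$, in which case we call the step a \emph{jump}.
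\end{itemize}
We say that $\varphi$ is \emph{isolated} if $d_V(v,v') \leq n/2$ whenever there is a detour of length $n$ from $\varphi(v)$ to $\varphi(v')$.
\end{definition}

\noindent
When $V=U$, we use the same generating set on both sides. Our criterion is the following.

\begin{thm}\label{thm:Criterion}
Let $U$ be a group with a finite generating set $S$, and let $\varphi : U \to U$ be isolated. Then $t$ is weakly contracting in
$$G:= \langle U,t \mid tut^{-1}=\varphi(u) \ (u \in U) \rangle.$$
\end{thm}

\begin{proof}
We work in $\mathrm{Cay}(G,S \cup \{t\})$ and set $H:=\varphi(U)$. The homomorphism $G \to \Z$ that kills $U$ and sends $t$ to $1$ shows that $\langle t \rangle$ is a geodesic line.

\medskip \noindent
The cosets $t^kU$, $k \in \Z$, form a line in the Bass--Serre tree. Say that $x \in G$ has \emph{level} $k$ if $t^kU$ is the vertex of this line closest to $xU$. The only edges of the Cayley graph whose endpoints have different levels are the edges
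$$[t^k\varphi(u), \ t^{k+1}u], \quad u \in U, \ k \in \Z,$$
which we call \emph{vertical}. They are labelled by $t$, and they include the edges of $\langle t \rangle$. The non-vertical edges that leave $t^kU$ are the edges $[t^ku,t^kut]$ with $u \notin H$. A path that leaves $t^kU$ along such an edge must come back across the same edge of the tree, and so at a point of $t^kuH$.

\medskip \noindent
Give weight $0$ to the vertical edges, and weight $2^k$ to every edge whose endpoints both have level $k$. Let $m(x)$ be the infimum of the weights of the paths from $x$ to $\langle t \rangle$.

\begin{claim}\label{claim:Push}
Let $x$ have level $k$. Every path from $x$ to $\langle t \rangle$ can be replaced by one of no greater weight whose vertices all have level $\geq k$.
\end{claim}

\noindent
Extending the path along $\langle t \rangle$ costs nothing, so assume that it ends at $t^k$. Suppose the least level $j$ that it visits is less than $k$. A maximal subpath at level $j$ is preceded and followed by vertical edges between levels $j$ and $j+1$. It therefore goes from $t^j\varphi(v)$ to $t^j \varphi(v')$ for some $v,v' \in U$. By the description above, its successive visits to $t^jU$ form, after translation by $t^{-j}$, a detour. If $n$ is the length of this detour, the subpath has weight at least $2^jn$.

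\medskip \noindent
Since $\varphi$ is isolated, $t^{j+1}v$ and $t^{j+1}v'$ are joined inside $t^{j+1}U$ by a path of weight at most $2^{j+1} \cdot n/2$. Substitute it for our subpath and the two adjacent vertical edges. Doing so for all maximal subpaths at level $j$ raises the least level visited, and Claim~\ref{claim:Push} follows by iteration.

\begin{claim}\label{claim:Distance}
If $x$ has level $k$, then $d(x, \langle t \rangle) \leq 2^{1-k}m(x)$.
\end{claim}

\noindent
Take a path from $x$ to $\langle t \rangle$ whose vertices have level $\geq k$. Let $k_1, \ldots, k_r$ be the levels of its successive non-vertical edges, and set $k_0:=k$. Every vertical stretch represents a power of $t$. So, after removing backtracking, the stretch before the $i$th non-vertical edge has length $|k_i-k_{i-1}|$. The final stretch lies in $\langle t \rangle$ and can be discarded. Hence
$$d(x,\langle t \rangle) \leq \sum_{i=1}^r \big( 1+2(k_i-k) \big) \leq 2^{1-k} \sum_{i=1}^r 2^{k_i}.$$
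The last sum is the weight of the path, so Claim~\ref{claim:Distance} follows from Claim~\ref{claim:Push}.

\medskip \noindent
In particular, $m$ is positive outside $\langle t \rangle$. Define $\rho(t^k):=k$, and $\rho(x):=\log_2 m(x)$ for $x \notin \langle t \rangle$. If $x \notin \langle t \rangle$ is adjacent to $t^k$, then $x \in t^kU$, so $2^{k-1} \leq m(x) \leq 2^k$ and $|\rho(x)-k| \leq 1$. If $x,y \notin \langle t \rangle$ are adjacent and $x$ has level $k$, then $m(y) \leq m(x)+2^k$, and Claim~\ref{claim:Distance} gives
\begin{equation}\label{eq:gradient}
\rho(y)-\rho(x) \leq \log_2 \left( 1+ \frac{2}{d(x,\langle t \rangle)} \right) \leq \frac{3}{d(x, \langle t \rangle)}.
\end{equation}
Thus $\rho$ varies by at most $3$ along any edge.

\medskip \noindent
Finally, let $D:=d(x,\langle t \rangle)>0$ and suppose $d(x,y) \leq D/2$. A geodesic from $x$ to $y$ has at most $D/2$ edges and stays at distance $\geq D/2$ from $\langle t \rangle$. So $|\rho(x)-\rho(y)| \leq 3$ by (\ref{eq:gradient}). The map $\pi(x):=t^{\lfloor \rho(x) \rfloor}$ therefore satisfies Definition~\ref{def:weak} with $K=4$ and $\epsilon=1/2$.
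\end{proof}

\section{Constructing isolated embeddings}\label{section:Isolated}

\subsection{Erasing words by conjugation}

\noindent
Let $F$ be the free group on $\theta_a,\theta_b,\theta_c$. Let $\nu : F \to F(b,c)$ be the injective homomorphism given by
$$\nu(\theta_a)=c, \quad \nu(\theta_b)=bcb^{-1}, \quad \nu(\theta_c)=b^2cb^{-2}.$$
The elements of $\nu(F)$ have exponent sum zero in $b$. The group $F$ acts on the free group $F(a,b,c)$ by the automorphisms
$$\alpha_h : \quad a \mapsto a\nu(h), \quad b \mapsto b, \quad c \mapsto c \qquad (h \in F).$$
Set $S:=\{a,b,c,\theta_a,\theta_b,\theta_c,q\}$, and let $M$ be the group generated by $S$ with the twelve relations
\begin{equation}\label{eq:M}
\theta_x y \theta_x^{-1} = \alpha_{\theta_x}(y), \qquad q^{-1}\theta_xq=x\theta_x \qquad (x,y \in \{a,b,c\}).
\end{equation}

\begin{lemma}\label{lem:Hydra}
For every word $w$ in the letters $a,b^{\pm 1},c^{\pm 1}$, there exists $h \in F$ such that $qw=hqh^{-1}$ in $M$.
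\end{lemma}

\begin{proof}
The relations give $\theta_xq\theta_x^{-1}=qx$. So, for every $w' \in F(a,b,c)$,
$$\theta_x^{-1}(qxw')\theta_x = q \, \alpha_{\theta_x}^{-1}(w') \quad \text{if } x \in \{a,b,c\},$$
$$\theta_x(qx^{-1}w')\theta_x^{-1} = q \, \alpha_{\theta_x}(w') \quad \text{if } x \in \{b,c\}.$$
Thus a conjugation deletes the first letter of $w$, at the price of inserting a word in $b^{\pm 1},c^{\pm 1}$ immediately after each remaining occurrence of $a$. No letter $a^{-1}$ is created.

\medskip \noindent
If the deleted letter is $a$, the number of occurrences of $a$ decreases. Otherwise this number is unchanged, and the longest prefix without $a$ gets shorter. So we reach the empty word after finitely many conjugations.
\end{proof}

\noindent
Enumerate the fourteen letters of $S^{\pm 1}$ as $s_0, \ldots, s_{13}$, and set
$$w(s_i):= \prod_{j=1}^{30} ab^{30i+j}.$$
Extend $w$ to words over $S^{\pm 1}$ letter by letter. We stress that a letter and its inverse receive unrelated words, so that $a^{-1}$ never occurs and Lemma~\ref{lem:Hydra} applies to every $w(r)$.

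\begin{definition}
Let $V$ be a quotient of the free group $F(S)$. We denote by $M(V)$ the quotient of $M$ obtained by adding the relation $w(r)=1$ for every word $r$ over $S^{\pm 1}$ that is trivial in $V$.
\end{definition}

\noindent
Both $V$ and $M(V)$ are generated by $S$. The remainder of this section proves the following.

\begin{thm}\label{thm:Isolated}
For every quotient $V$ of $F(S)$, the homomorphism $\varphi : V \to M(V)$ given by $s_i \mapsto w(s_i)$ is injective and isolated.
\end{thm}

\subsection{A small cancellation quotient}\label{section:SC}

\noindent
Fix $V$. Let $P$ be the quotient of $F(a,b,c)$ by the relations $\alpha_h(w(r))=1$, where $h \in F$ and $r$ is trivial in $V$. The action of $F$ descends to $P$. In $P \rtimes F$, the subgroup
$$F':= \langle a\theta_a, \ b\theta_b, \ c\theta_c \rangle$$
projects isomorphically onto $F$. Comparing presentations, we see that $M(V)$ is the HNN extension of $P \rtimes F$ whose stable letter $q$ conjugates $F$ to $F'$.

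\medskip \noindent
To study $P$, take a copy $V_h$ of $V$ for every $h \in F$, and write $v_h$ for the copy of $v \in V$. Set
$$A:= F(b,c) \ast \underset{h \in F}{\ast} V_h \quad \text{and} \quad r_{h,i}:= \left( \prod_{j=1}^{30} a \, \nu(h)b^{30i+j} \right) (s_i)_h^{-1} \ \in A \ast \langle a \rangle.$$
Eliminating the generators $(s_i)_h$ shows that $P$ is the quotient of $A \ast \langle a \rangle$ by the normal closure $N$ of the $r_{h,i}$.

\medskip \noindent
Each $r_{h,i}$ has the form $a\tau_1 \cdots a\tau_{30}$ with $\tau_j \in A$, and we call the $\tau_j$ its \emph{coefficients}. The retraction $A \to F(b,c)$ sends $\tau_j$ to $\nu(h)b^{30i+j}$. From this element we read first the positive integer $30i+j$, as the exponent sum in $b$, and then $h$. Therefore:
\begin{itemize}
	\item[$(\ast)$] the coefficients attached to distinct triples $(h,i,j)$ are distinct, and no coefficient is the inverse of a coefficient.
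\end{itemize}

\begin{lemma}\label{lem:Area}
The group $A$ embeds in $P$. An element of $N$ with $\ell$ syllables in $A \ast \langle a \rangle$ is a product of at most $\ell/20$ conjugates of the $r_{h,i}^{\pm 1}$.
\end{lemma}

\begin{proof}
Consider the symmetrised set generated by the $r_{h,i}$, in the sense of \cite[Section~V.9]{LS77}. Its elements have at least $60$ syllables. In a piece with four or more syllables, the second and third syllables are entire syllables of both relators involved, and one of them is a coefficient or the inverse of one. By $(\ast)$, it determines the cyclic relator, its orientation, and its own position, so the two relators coincide. Thus pieces have at most three syllables, and the condition $C'(1/12)$ holds.

\medskip \noindent
By Greendlinger's lemma for free products \cite[Theorem~V.9.3]{LS77}, the factors embed in the quotient, and every non-trivial element of $N$ contains more than three quarters of a relator. Replacing this subword by the inverse of the rest of the relator removes at least $20$ syllables. The bound follows by induction.
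\end{proof}

\noindent
We record another consequence of $(\ast)$ for use in Section~\ref{section:Aspherical}.

\begin{lemma}\label{lem:Aspherical}
The complex obtained from the wedge of a $K(A,1)$ and a circle labelled $a$, by attaching one disc along each $r_{h,i}$, is aspherical.
\end{lemma}

\begin{proof}
As $A$ embeds in $P$, the components of the preimage of the $K(A,1)$ in the universal cover are contractible. Collapsing each of them to a point yields a homotopy equivalent polygonal complex whose faces are $30$-gons.

\medskip \noindent
The link of a vertex has vertex set $A \times \{\mathrm{in},\mathrm{out}\}$, with one edge from $(g,\mathrm{in})$ to $(g\tau,\mathrm{out})$ for each $g \in A$ and each coefficient $\tau$. It is bipartite, and by $(\ast)$ it has no multiple edges, so its girth is at least $4$. If we make every face a regular Euclidean polygon, all angles are at least $\pi/2$ and the link condition holds. Being simply connected, the complex is CAT(0) \cite[Chapter~II.5]{BH99}, hence contractible.
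\end{proof}

\subsection{Estimating detours}

\begin{proof}[Proof of Theorem~\ref{thm:Isolated}.]
The map $\varphi$ identifies $V$ with the factor $V_1$ of $A$ indexed by $1 \in F$. It is injective because $A \leq P \leq P \rtimes F \leq M(V)$. Write $H:=\varphi(V)=V_1$. After translating by an element of $H$, it suffices to consider a detour $u_0=1, \ldots, u_n=\varphi(v)$ with $n \geq 1$, and to show that $|v|_V \leq n/2$.

\begin{claim}\label{claim:NoQ}
There is a sequence from $1$ to $\varphi(v)$ inside $P \rtimes F$ with at most $n$ steps, each of which is either a jump, or right multiplication by $x^{\pm 1}$, $\theta_x^{\pm 1}$ or $(x\theta_x)^{\pm 1}$ with $x \in \{a,b,c\}$.
\end{claim}

\noindent
Let $\eta : M(V) \to F$ be the retraction that kills $a,b,c,q$. It kills $H$, so each step of the detour moves the image under $\eta$ by at most one edge.

\medskip \noindent
Suppose $j \geq i+2$, and that $u_i$ and $u_j$ lie in $P \rtimes F$ while the terms between them do not. Only the steps labelled $q^{\pm 1}$ change the left coset of $P \rtimes F$. So this part of the detour leaves and returns across the same edge of the Bass--Serre tree, and $u_i^{-1}u_j$ belongs to $F$ or to $F'$. Both subgroups are mapped isomorphically onto $F$ by $\eta$, and $\eta(u_i^{-1}u_j)$ has length at most $j-i$. Hence $u_i^{-1}u_j$ is a product of at most $j-i$ elements $\theta_x^{\pm 1}$ or $(x\theta_x)^{\pm 1}$. Making this substitution for all such pairs $i,j$ proves Claim~\ref{claim:NoQ}.

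\medskip \noindent
Write the terms of the new sequence as $ph$ with $p \in P$ and $h \in F$, and follow the coordinate $p$. A step that is not a jump either fixes $p$ or multiplies it by some $\alpha_{h'}(x)^{\pm 1}$, which is a product of at most two letters from $\langle a \rangle$ and $F(b,c)$. A jump from $ph$ multiplies $p$ by one letter from $hHh^{-1}=V_h$. Since $ph \notin H$ at a jump, we cannot have both $h=1$ and $p \in V_1$.

\medskip \noindent
Append the letter $v_1^{-1} \in V_1$ to the letters obtained in this way. We get a word $W$ with at most $2n+1$ letters, taken from the factors $\langle a \rangle$, $F(b,c)$ and $V_h$, that represents an element of $N$. When $W$ is read in $P$ starting from $1$, its last letter is the only letter from $V_1$ that is read at a point of $V_1$.

\medskip \noindent
We now compare $|v|_V$ with the area of $W$, in the spirit of \cite[Lemma~2.27]{Osi06}. For $p \in P$ and a word $g_1 \cdots g_k$ in the factors, let $p_i:=pg_1 \cdots g_i \in P$ and define
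$$\beta(p, g_1 \cdots g_k):= \sum \big( |p_i|_V-|p_{i-1}|_V \big),$$
where the sum runs over the indices $i$ such that $g_i$ is a letter from $V_1$ and $p_{i-1} \in V_1$. This number does not change when we delete a trivial letter or merge two consecutive letters from the same factor. So $\beta$ is a function on $P \times (A \ast \langle a \rangle)$, and it satisfies
$$\beta(p,gg')=\beta(p,g)+\beta(pg,g').$$
It follows that $\beta(1,\cdot)$ is a homomorphism on $N$, and that $\beta(1,grg^{-1})=\beta(g,r)$ for $r \in N$.

\medskip \noindent
A relator $r_{h,i}$ has at most one letter from $V_1$, and this letter has length at most $1$ in $V$. Hence $|\beta(p,r_{h,i})| \leq 1$ for all $p$. By Lemma~\ref{lem:Area},
$$|v|_V = |\beta(1,W)| \leq \frac{2n+1}{20} \leq \frac{n}{2},$$
as required.
\end{proof}

\section{A Morse element without acylindrical hyperbolicity}\label{section:Group}

\noindent
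The group of Theorem~\ref{thm:main} is
$$G:= \left\langle S, \ t \ \middle| \ \text{the relations (\ref{eq:M})}, \ \ ts_it^{-1}=w(s_i) \ \ (0 \leq i \leq 13) \right\rangle.$$
Let $\chi : G \to \Z$ be the homomorphism that kills $S$ and sends $t$ to $1$. The theorem is the combination of Propositions~\ref{prop:HNN}, \ref{prop:Actions} and~\ref{prop:Aspherical} below with Lemma~\ref{lem:Weak}.

\subsection{The stable letter}

\begin{prop}\label{prop:HNN}
There is a quotient $U$ of $F(S)$ such that $s_i \mapsto w(s_i)$ defines an isolated endomorphism $\varphi$ of $U$, and $G$ is the ascending HNN extension of $U$ along $\varphi$. The element $t$ is weakly contracting in $G$, and $G$ contains $\mathbb{F}_2 \times \mathbb{F}_2$.
\end{prop}

\begin{proof}
Set $U_0:=F(S)$ and $U_{k+1}:=M(U_k)$, and let $R_k$ be the set of words over $S^{\pm 1}$ that are trivial in $U_k$. We have $R_0 \subset R_1$, and so $R_k \subset R_{k+1}$ for all $k$ by induction. Let $U$ be the quotient of $F(S)$ in which the set of trivial words is $R:=\bigcup_k R_k$. The words that follow from (\ref{eq:M}) and $w(R)$ are exactly those of $\bigcup_k R_{k+1}=R$. In other words, $M(U)=U$, and Theorem~\ref{thm:Isolated} shows that $\varphi$ is an isolated endomorphism.

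\medskip \noindent
The defining relations of $G$ hold in the ascending HNN extension. Conversely, $trt^{-1}=w(r)$ in $G$ for every word $r$. So, if the words of $R_k$ are trivial in $G$, then so are those of $R_{k+1}$. All the relations of $U$ therefore hold in $G$, and the two groups coincide.

\medskip \noindent
Theorem~\ref{thm:Criterion} now applies to $t$. Finally, $F(b,c)$ embeds in $P$ by Lemma~\ref{lem:Area}, so $F(b,c) \times F \leq P \rtimes F \leq U \leq G$.
\end{proof}

\subsection{Actions on hyperbolic spaces}

\noindent
We begin with a general observation.

\begin{lemma}\label{lem:Coset}
Let $L$ be a group acting on a hyperbolic space, $H \leq L$ a subgroup, and $q \in L$. If all the elements of $qH$ are conjugate in $L$, then the action of $H$ is not of general type.
\end{lemma}

\begin{proof}
Suppose $f,g \in H$ are loxodromic and that their fixed points $f^\pm, g^\pm$ at infinity are pairwise distinct. After inverting $g$ if necessary, $g^- \neq qf^+$. Fix a basepoint $o$ and set $k_n:=qf^ng^n$. Then $k_no \to qf^+$ and $k_n^{-1}o \to g^-$. So $d(o,k_no) \to \infty$, while the Gromov product $(k_no \mid k_n^{-1}o)_o$ stays bounded.

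\medskip \noindent
The stable translation length of an isometry $k$ is at least $d(o,ko)-2(ko \mid k^{-1}o)_o$ minus a constant depending only on the space. Hence the translation lengths of the $k_n$ tend to infinity. This is impossible, since the $k_n$ are all conjugate.
\end{proof}

\begin{prop}\label{prop:Actions}
We have $[G,G]=\ker \chi$, and every element of this subgroup is a commutator. No finite-index subgroup of $G$ has an action of general type on a hyperbolic space.
\end{prop}

\begin{proof}
Let $H:=\varphi(U)$ and $L:=\ker \chi$. By Proposition~\ref{prop:HNN}, $L$ is the increasing union of the subgroups $t^{-k}Ht^k$, $k \geq 0$. Every $u \in H$ is represented by some $w(r)$, so Lemma~\ref{lem:Hydra} provides $h \in F$ with $qu=hqh^{-1}$. In particular $u$ is a commutator, which proves the first assertion.

\medskip \noindent
We have also shown that $qH$ lies in a single conjugacy class of $L$, and so does each $t^{-k}(qH)t^k$. Any two elements of $L$ belong to a common $t^{-k}Ht^k$. By Lemma~\ref{lem:Coset}, $L$ has no action of general type. Neither does any subgroup of $G$ containing $L$. Indeed, such an action would provide a Schottky subgroup, whose commutator subgroup lies in $L$ and still acts with general type.

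\medskip \noindent
It remains to see that every finite-index subgroup contains $L$. In a finite quotient of $G$, the images $\bar{H} \leq \bar{U}$ of $H$ and $U$ are conjugate, hence equal. Then $\bar{U}=\bar{q}\bar{H}$ lies in a single conjugacy class, so it is trivial. Hence the image of $L$ is trivial.
\end{proof}

\subsection{Asphericity}\label{section:Aspherical}

\begin{prop}\label{prop:Aspherical}
The presentation complex of $G$ is aspherical.
\end{prop}

\begin{proof}
We use the fact that a graph of aspherical spaces with $\pi_1$-injective edge maps is aspherical. Applying it first to the letters $\theta_x$ and then to $q$ shows that the presentation complex $Y_0$ of $M$ is aspherical.

\medskip \noindent
The infinite cyclic cover associated with $\chi$ consists of copies of $Y_0$ indexed by $\Z$, consecutive copies being joined by a $t$-edge and fourteen discs. Let $Y_n$ be the part of this cover spanned by the copies $0, \ldots, n$. Its fundamental group is generated by the loops $S$ in the copy $0$. Every compact subset of the cover lies in a translate of some $Y_n$, so it suffices to prove by induction that each $Y_n$ is aspherical.

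\medskip \noindent
Assume that $Y_n$ is aspherical, and use the notation of Section~\ref{section:SC} with $V:=\pi_1(Y_n)$. After collapsing a $t$-edge, $Y_{n+1}$ is the wedge $Y_0 \vee Y_n$ with fourteen discs, which identify the loops $s_i$ of $Y_n$ with the loops $w(s_i)$ of $Y_0$. Let $Z$ be obtained from it by removing the $q$-edge of $Y_0$ and the three discs attached to this edge. Then $\pi_1(Z)=P \rtimes F$.

\medskip \noindent
Consider the cover of $Z$ corresponding to $P$. It contains a tree of roses on $a,b,c$, indexed by $F$ and glued along homotopy equivalences. This tree of roses deformation retracts onto the rose indexed by $1$, and the loop $w(s_i)$ in the rose indexed by $h$ becomes $\alpha_h(w(s_i))$. To each rose is attached a copy of $Y_n$, together with its fourteen discs. So the cover is homotopy equivalent to the complex of Lemma~\ref{lem:Aspherical}, and $Z$ is aspherical.

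\medskip \noindent
Finally, $Y_{n+1}$ is homotopy equivalent to a graph of spaces with vertex space $Z$ and edge space a rose, attached along the free subgroups $F$ and $F'$. It is therefore aspherical.
\end{proof}

\begin{remark}
Every finitely presented group $Q$ embeds in a finitely presented group satisfying (i)--(iii) of Theorem~\ref{thm:main}. To see this, add the generators of $Q$ to $S$ and its relations to (\ref{eq:M}), and define $w$ by the same formula. Then $M(V)$ acquires a free factor $Q$. A detour that leaves the other free factor comes back at the point where it left, so such excursions can be deleted before Claim~\ref{claim:NoQ}. The proofs of Propositions~\ref{prop:HNN} and~\ref{prop:Actions} are unchanged.
\end{remark}

\section{Acylindrical hyperbolicity and small divergence}\label{section:Divergence}

\subsection{Twisting by a distorted element}

\noindent
Let $B$ be a finitely generated group and $z \in B$ an element of infinite order, which we include in the generating set of $B$. Define
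$$\Gamma(B,z):= \langle B,e,t \mid [e,B]=1, \ tet^{-1}=ez \rangle,$$
generated by $e$, $t$ and the generators of $B$. This is an HNN extension of $E:=B \times \langle e \rangle$. It is also the mapping torus of the twist $t \mapsto zt$ of $B \ast \langle t \rangle$, since
\begin{equation}\label{eq:twist}
e^{-m}te^m=z^mt \quad \text{for all } m \in \Z.
\end{equation}
Mapping tori of twists of free groups are a classical source of polynomial divergence \cite{Ger94, Mac02}. The point here is that, when $\langle z \rangle$ is distorted in $B$, the long element $e^m$ almost commutes with all the generators.

\begin{prop}\label{prop:Twist}
The group $\Gamma(B,z)$ is acylindrically hyperbolic. There are constants $c,C>0$ such that, for all large $n$,
$$c \, n \min_{m \geq \delta n/2} |z^m|_B \ \leq \ \Div(n) \ \leq \ C \min_{m \geq 2n} \big( m+n|z^m|_B \big).$$
\end{prop}

\begin{proof}
By \cite[Corollary~2.3]{MO15}, an HNN extension is acylindrically hyperbolic if both associated subgroups are proper and one of them has finite intersection with one of its conjugates. This applies here, because $\langle e \rangle \cap t \langle e \rangle t^{-1} = \langle e \rangle \cap \langle ez \rangle$ is trivial.

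\medskip \noindent
Let $\psi : \Gamma(B,z) \to \Z$ send $e$ to $1$ and kill $B$ and $t$. Then $|g| \geq |\psi(g)|$ for all $g$.

\begin{claim}\label{claim:Undistorted}
For every $g \in E$, we have $|g|_E \leq 2|g|$.
\end{claim}

\noindent
Take a geodesic from $1$ to $g$. Each of its excursions outside $E$ represents an element $e^j$ or $(ez)^j$ of an associated subgroup. Applying $\psi$ shows that the excursion has length at least $|j|$. It can therefore be replaced by a path in $E$ that is at most twice as long, which proves Claim~\ref{claim:Undistorted}.

\medskip \noindent
For the upper bound, let $|x|=n$ and $m \geq 2n$. Choose $\sigma=\pm 1$ with $\sigma\psi(x) \geq 0$. The path $(xe^{\sigma j})_{0 \leq j \leq m}$ satisfies
$$|xe^{\sigma j}| \geq \max(j,n-j) \geq n/2.$$
Next, let $x=g_0, \ldots, g_n=1$ be a geodesic. By (\ref{eq:twist}), two consecutive points $g_ie^{\sigma m}$ differ by a generator, by the inverse of one, or by $(z^{\sigma m}t)^{\pm 1}$. So they are joined by a path of length at most $|z^m|_B+1$, along which $|\psi| \geq m-n \geq n$. We have thus joined $x$ to $e^m$ or $e^{-m}$ by a path of length at most $m+n(|z^m|_B+1)$ whose vertices have length $\geq n/2$.

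\medskip \noindent
To join $e^m$ to $e^{-m}$, choose $b \in B$ with $|b|_B=n$, and travel in $E$ from $e^m$ to $be^m$, then to $be^{-m}$, then to $e^{-m}$. This path has length $2n+2m$, and its vertices have length $\geq n/2$ by Claim~\ref{claim:Undistorted}. The upper bound follows.

\medskip \noindent
For the lower bound, consider a path from $t^{-n}$ to $t^n$ whose vertices have length $\geq \delta n$. For $-n \leq k \leq n$, let $y_k$ be its first vertex in $t^kE$. The Bass--Serre tree shows that the $y_k$ occur in order and have the form $y_k=t^ke^{m_k}$. For $k>-n$, the vertex preceding $y_k$ is $t^{k-1}(ez)^{m_k}$. The subpath from $y_{k-1}$ to this vertex represents $e^{m_k-m_{k-1}}z^{m_k}$, so it has length at least $|z^{m_k}|_B/2$ by Claim~\ref{claim:Undistorted}. If $|k| \leq \delta n/2$, then $|y_k| \geq \delta n$ forces $|m_k| \geq \delta n/2$. Summing over these values of $k$ gives the lower bound.
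\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:NoContracting}.]
The group in the statement is $\Gamma(B,z)$ with $B=\langle s,z \mid szs^{-1}=z^2 \rangle$, where $|z^m|_B \asymp \log m$. By Proposition~\ref{prop:Twist}, it is acylindrically hyperbolic and $\Div(n) \asymp n \log n$. By Lemma~\ref{lem:Weak}, it has no weakly contracting element.
\end{proof}

\subsection{The optimal bound}

\begin{prop}\label{prop:Lower}
For every Cayley graph of a finitely generated acylindrically hyperbolic group, there exists $\lambda>0$ such that $\Div(r) > \lambda r \log\log r$ for infinitely many $r$.
\end{prop}

\begin{proof}
Fix an acylindrical action of the group on a geodesic hyperbolic space, a loxodromic element $g$, and a basepoint $o$. For each group element $x$, choose $i(x) \in \Z$ such that $g^{i(x)}o$ is a point of $\langle g \rangle o$ closest to $xo$. By the usual properties of projections to quasi-geodesics, there is an integer $\kappa \geq 1$ such that:
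\begin{itemize}
	\item $|i(x)-i(y)| \leq \kappa$ whenever $x$ and $y$ are adjacent in the Cayley graph;
	\item if $i(x)+\kappa \leq j \leq i(y)-\kappa$, then every geodesic from $xo$ to $yo$ passes within $\kappa$ of $g^jo$.
\end{itemize}
By acylindricity, there are integers $D,N_0 \geq 1$ such that at most $N_0$ elements move both $o$ and $g^Do$ by at most $2\kappa+1$. Call a pair $(x,u)$ \emph{crossing} if every geodesic from $xo$ to $xuo$ passes within $\kappa$ of both $o$ and $g^Do$. The constants $C_1,C_2,\ldots$ below depend only on these data and on the generating set.

\begin{claim}\label{claim:Count}
There are at most $C_1^{\ell+1}$ crossing pairs $(x,u)$ with $|u| \leq \ell$.
\end{claim}

\noindent
Fix $u$, and cut a geodesic from $o$ to $uo$ into $O(|u|+1)$ segments of length at most $1$. If $(x,u)$ is crossing, then each of $x^{-1}o$ and $x^{-1}g^Do$ is within $\kappa$ of one of these segments. If $x$ and $x'$ give the same ordered pair of segments, then $x'x^{-1}$ moves both $o$ and $g^Do$ by at most $2\kappa+1$. So there are $O((|u|+1)^2)$ choices for $x$. Summing over $u$ proves Claim~\ref{claim:Count}.

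\begin{claim}\label{claim:Exist}
Let $n$ be large, set $r:=|g^n|$, and assume that $\Div(r)<\infty$. There is a crossing pair $(x,u)$ with $|u| \leq C_2\Div(r)/r$ and $\delta r/2 \leq |x| \leq 2r+\Div(r)$.
\end{claim}

\noindent
Take a path from $g^{-n}$ to $g^n$, of length at most $\Div(r)$, whose vertices have length $\geq \delta r$. For $0 \leq j \leq n$, let $x_j$ be its first vertex with $i(x_j) \geq j$, so that $i(x_j) \leq j+\kappa$. Set $D':=D+3\kappa$. Whenever $j+D' \leq n$, the pair
$$\big( g^{-j-2\kappa}x_j, \ \ x_j^{-1}x_{j+D'} \big)$$
is crossing. Since $r \asymp n$, the number of multiples $j$ of $D'$ with $0 \leq j \leq n-D'$ and $|g^{j+2\kappa}| \leq \delta r/2$ is at least $r/C_2$. The corresponding subpaths from $x_j$ to $x_{j+D'}$ do not overlap, so one of them has length at most $C_2\Div(r)/r$. Its pair satisfies Claim~\ref{claim:Exist}.

\medskip \noindent
Now let $0<\lambda \leq 1$, and suppose that $\Div(r) \leq \lambda r \log\log r$ for all large $r$. Apply Claim~\ref{claim:Exist} with $n=2^{k^2}$. For all large $k$, we obtain a crossing pair $(x^{(k)},u^{(k)})$ with
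$$|u^{(k)}| \leq C_3 \lambda \log k \quad \text{and} \quad 2^{k^2}/C_3 \leq |x^{(k)}| \leq C_3 \, 2^{k^2} \log k.$$
The second estimate shows that these pairs are pairwise distinct for $k$ larger than some $k_0$. Claim~\ref{claim:Count} then gives $k-k_0 \leq C_1^{1+C_3\lambda \log k}$ for all large $k$. This is false as soon as $C_3 \lambda \log C_1<1$.
\end{proof}

\noindent
To choose $B$, we use the following case of a theorem of Olshanskii.

\begin{theorem*}[\cite{Ols97}]
Let $\ell : \Z \to \mathbb{N}$ be a computable, even, subadditive function that vanishes exactly at $0$. Assume that $\#\{m \mid \ell(m) \leq r\}$ grows at most exponentially with $r$. Then there are a finitely presented group $B$ and an element $z \in B$ such that $|z^m|_B \asymp \ell(m)$.
\end{theorem*}

\begin{proof}[Proof of Theorem~\ref{thm:Divergence}.]
The last assertion is Proposition~\ref{prop:Lower}, and the function $n \log n$ was realised in the proof of Theorem~\ref{thm:NoContracting}. For $n^\alpha$, apply Olshanskii's theorem to $\ell(m):=\lceil |m|^{\alpha-1} \rceil$, and then Proposition~\ref{prop:Twist}.

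\medskip \noindent
For $n \log\log n$, define the cost of an expression $m=\sum_i \pm 2^{k_i}$, with $k_i \geq 0$, to be $\sum_i \lceil \log_2(k_i+2) \rceil$. Let $\ell(m)$ be the least cost of an expression for $m$. There are at most $8^r$ expressions of cost $r$, and they can be listed effectively, so Olshanskii's theorem applies. If $\ell(m)=r$, then $|m| \leq r2^{2^r}$. Hence $\ell(m)$ is at least a constant times $\log\log m$ for large $m$. On the other hand, the power of two $m$ in $[2n,4n)$ satisfies $\ell(m)=O(\log\log n)$. Both bounds in Proposition~\ref{prop:Twist} are therefore of order $n\log\log n$.
\end{proof}

\addcontentsline{toc}{section}{References}

{\footnotesize
\begin{thebibliography}{DGO17}

\bibitem[ABD21]{ABD21}
C.~Abbott, J.~Behrstock, and M.~Durham.
\newblock Largest acylindrical actions and stability in hierarchically hyperbolic groups.
\newblock {\em Trans. Amer. Math. Soc. Ser. B}, 8, 2021.

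\bibitem[AZ26]{AZ26}
C.~Abbott and S.~Zbinden.
\newblock Preprint, 2026. See the account in \cite[Section~1.4]{DY26b}.

\bibitem[BBF15]{BBF15}
M.~Bestvina, K.~Bromberg, and K.~Fujiwara.
\newblock Constructing group actions on quasi-trees and applications to mapping class groups.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 122, 2015.

\bibitem[BD14]{BD14}
J.~Behrstock and C.~Dru\c{t}u.
\newblock Divergence, thick groups, and short conjugators.
\newblock {\em Illinois J. Math.}, 58, 2014.

\bibitem[Beh06]{Beh06}
J.~Behrstock.
\newblock Asymptotic geometry of the mapping class group and Teichm\"uller space.
\newblock {\em Geom. Topol.}, 10, 2006.

\bibitem[BH99]{BH99}
M.~Bridson and A.~Haefliger.
\newblock {\em Metric spaces of non-positive curvature}.
\newblock Springer, 1999.

\bibitem[BT21]{BT21}
N.~Brady and H.~C. Tran.
\newblock Divergence of finitely presented groups.
\newblock {\em Groups Geom. Dyn.}, 15, 2021.

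\bibitem[CG25]{CG25}
L.~Ciobanu and A.~Genevois.
\newblock Contracting elements and conjugacy growth in Coxeter groups, graph products, and further groups.
\newblock {\em arXiv:2504.15636}, 2025.

\bibitem[CS15]{CS15}
R.~Charney and H.~Sultan.
\newblock Contracting boundaries of CAT(0) spaces.
\newblock {\em J. Topol.}, 8, 2015.

\bibitem[DGO17]{DGO17}
F.~Dahmani, V.~Guirardel, and D.~Osin.
\newblock Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces.
\newblock {\em Mem. Amer. Math. Soc.}, 245, 2017.

\bibitem[DMS10]{DMS10}
C.~Dru\c{t}u, S.~Mozes, and M.~Sapir.
\newblock Divergence in lattices in semisimple Lie groups and graphs of groups.
\newblock {\em Trans. Amer. Math. Soc.}, 362, 2010.

\bibitem[DR13]{DR13}
W.~Dison and T.~Riley.
\newblock Hydra groups.
\newblock {\em Comment. Math. Helv.}, 88, 2013.

\bibitem[DY26a]{DY26a}
L.~Ding and W.~Yang.
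\newblock Growth gaps and exponential genericity in acylindrically hyperbolic groups.
\newblock {\em arXiv:2607.25578}, 2026.

\bibitem[DY26b]{DY26b}
L.~Ding and W.~Yang.
\newblock Sublinear projection tracking in acylindrically hyperbolic groups.
\newblock {\em arXiv:2607.25555}, 2026.

\bibitem[Ger94]{Ger94}
S.~Gersten.
\newblock Quadratic divergence of geodesics in CAT(0) spaces.
\newblock {\em Geom. Funct. Anal.}, 4, 1994.

\bibitem[GY22]{GY22}
I.~Gekhtman and W.~Yang.
\newblock Counting conjugacy classes in groups with contracting elements.
\newblock {\em J. Topol.}, 15, 2022.

\bibitem[LS77]{LS77}
R.~Lyndon and P.~Schupp.
\newblock {\em Combinatorial group theory}.
\newblock Springer, 1977.

\bibitem[Mac02]{Mac02}
N.~Macura.
\newblock Detour functions and quasi-isometries.
\newblock {\em Q. J. Math.}, 53, 2002.

\bibitem[MM99]{MM99}
H.~Masur and Y.~Minsky.
\newblock Geometry of the complex of curves I: hyperbolicity.
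\newblock {\em Invent. Math.}, 138, 1999.

\bibitem[MO15]{MO15}
A.~Minasyan and D.~Osin.
\newblock Acylindrical hyperbolicity of groups acting on trees.
\newblock {\em Math. Ann.}, 362, 2015.

\bibitem[Ols97]{Ols97}
A.~Olshanskii.
\newblock On subgroup distortion in finitely presented groups.
\newblock {\em Sb. Math.}, 188, 1997.

\bibitem[OOS09]{OOS09}
A.~Olshanskii, D.~Osin, and M.~Sapir.
\newblock Lacunary hyperbolic groups.
\newblock {\em Geom. Topol.}, 13, 2009.

\bibitem[OS02]{OS02}
A.~Olshanskii and M.~Sapir.
\newblock Non-amenable finitely presented torsion-by-cyclic groups.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 96, 2002.

\bibitem[Osi06]{Osi06}
D.~Osin.
\newblock Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems.
\newblock {\em Mem. Amer. Math. Soc.}, 179, 2006.

\bibitem[Osi16]{Osi16}
D.~Osin.
\newblock Acylindrically hyperbolic groups.
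\newblock {\em Trans. Amer. Math. Soc.}, 368, 2016.

\bibitem[RV21]{RV21}
K.~Rafi and Y.~Verberne.
\newblock Geodesics in the mapping class group.
\newblock {\em Algebr. Geom. Topol.}, 21, 2021.

\bibitem[Sis16]{Sis16}
A.~Sisto.
\newblock Quasi-convexity of hyperbolically embedded subgroups.
\newblock {\em Math. Z.}, 283, 2016.

\bibitem[Wag24]{Wag24}
F.~Wagner.
\newblock Malnormal subgroups of finitely presented groups.
\newblock Preprint, 2024.

\end{thebibliography}
}

\end{document}
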